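\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\def\HH{\mathbb H}
\def\ZZ{\mathbb Z}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\length}{length}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{remark}[theo]{Remark}

\begin{document}
\title[A uniform gap for $\lambda_{2g-2}$]{For hyperbolic surfaces, the gap $\lambda_{2g-2}-\frac14$ is uniform in the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Otal and Rosas proved that $\lambda_{2g-2}>\frac14$ on a closed hyperbolic surface of genus $g$. We prove that $\lambda_{2g-2}>\frac14+\ell^{C}$, where $\ell$ is the minimum of the systole and $1/e$, and $C$ is a universal constant. The earlier estimates of this gap tend to $0$ as the genus grows. We also prove that the gap is at least $c/\log^2(2g/\ell)$, which is the optimal order when $\ell\le 1/g$. The main point is that regions of large injectivity radius lower the topological bound $2g-2$ by more than the number of eigenvalues they create near $\frac14$.
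\end{abstract}
\maketitle

\section{Introduction}

Let $S=\Gamma\backslash\HH$ be a closed orientable hyperbolic surface of genus $g$, and let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $-\Delta$. We write $n(t)$ for the number of eigenvalues $\le t$, $\inj(x)$ for the injectivity radius at $x$, and $|A|$ for the area of $A\subset S$. Put
\[
\ell=\min\{\sys(S),1/e\},\qquad L=\log(1/\ell)\ge1 .
\]
The letters $c,C$ denote positive universal constants, which may change from line to line.

\begin{theo}\label{main}
There is a universal constant $C$ such that, for every $g\ge 2$ and every closed hyperbolic surface of genus $g$,
\[
\lambda_{2g-2}>\tfrac14+\ell^{C}.
\]
More precisely, $n\bigl(\tfrac14+\ell^{C}\bigr)\le 2g-2-\ell^{C}\,\bigl|\{\inj\ge CL\}\bigr|$.
\end{theo}

The inequality $\lambda_{2g-2}>\frac14$ is the theorem of Otal and Rosas \cite{OR}. Buser's examples \cite{Bu1} show that the index cannot be lowered and that the gap tends to $0$ with the systole. He also showed that $\lambda_{2g-2}$ is larger than a small universal constant \cite[Theorem 8.1.4]{Bu2}. Mondal \cite{M} gave the first explicit gap above $\frac14$. His constant depends only on the systole once the genus is fixed, and it is of order $\min\{1/g,\sys(S)^2/g^2\}$. Ballmann, Matthiesen and Mondal \cite{BMM1,BMM2} proved that
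\[
\lambda_{2g-2}>\Lambda(S)\ge\frac14+\frac{\sys(S)^2}{|S|^2},
\]
where the \emph{analytic systole} $\Lambda(S)$ is the infimum of the first Dirichlet eigenvalues of the discs and annuli in $S$. No lower bound for $\Lambda(S)$ can give Theorem \ref{main}. Indeed, surfaces of systole $\ge1$ may contain arbitrarily large embedded balls, and then $\Lambda(S)$ is arbitrarily close to $\frac14$.

The second inequality of Theorem \ref{main} also restricts the surfaces which attain the bound of Otal and Rosas: \emph{if $\lambda_{2g-3}\le\frac14$, then $\inj\le CL$ everywhere.} Jammes \cite{J} had shown that such surfaces have bounded systole.

Our second result has the right dependence on the systole, at the price of an exponentially small error in the count.

\begin{theo}\label{second}
There is a universal constant $c>0$ such that, for every $K\ge L$,
\[
n\Bigl(\frac14+\frac{c}{K^2}\Bigr)\le(2g-2)(1+e^{-K}).
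\]
In particular $\lambda_{2g-2}>\frac14+c/\log^2(2g/\ell)$.
\end{theo}

The last bound is optimal up to a constant when $\ell\le1/g$ (Remark \ref{sharp}). It is natural to expect a gap $c/L^2$ in all cases. We have not been able to prove this; see the last section.

\medskip
\noindent{\bf Method.} Following S\'evennec \cite{Se}, Otal and Rosas bound the dimension of a space of functions by a Borsuk--Ulam argument, which applies when each function has a nodal domain with non-cyclic fundamental group. In Section \ref{stop} we give a localized form of this argument. The dimension is bounded by the area of a subsurface, and this subsurface can be made to miss part of $S$. The proof uses a box complex, as in Lov\'asz's approach to Kneser's conjecture \cite{Lo,Mat}. It also uses the induction by links and deletions which underlies the ordered matching bound for edge ideals \cite{CV}.

To localize the nodal domains we cut functions by a partition of unity. The errors are absorbed by a Hardy inequality for functions supported in discs and annuli, proved in Section \ref{shardy}. It holds off an exceptional set of exponentially small size. In Section \ref{snodal} we dispose of that set by linear conditions. The proof of Theorem \ref{main} then compares the number of conditions with the area that has been saved.

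\section{The core of an open set}\label{stop}

We count the trivial group as cyclic. An open set $U\subset S$ is \emph{elementary} if the fundamental group of each of its components has cyclic image in $\Gamma$. For a non-elementary component, take the convex hull of the limit set of this image. Its interior projects to an open subsurface of $S$ bounded by simple closed geodesics. It is the subsurface obtained from the component by filling in the complementary discs and straightening the boundary. The union of these subsurfaces is the \emph{core} $\Sigma(U)$. We use the following standard facts:
\begin{itemize}
\item $|\Sigma(U)|$ is a multiple of $2\pi$, and it is $0$ only if $U$ is elementary;
\item $\Sigma(\Sigma(U))=\Sigma(U)$, and $U\subset V$ implies $\Sigma(U)\subset\Sigma(V)$;
\item disjoint open sets have disjoint cores.
\end{itemize}

\begin{lem}\label{area}
Let $U$ be the interior of a compact subsurface with piecewise smooth boundary. Each boundary geodesic of $\Sigma(U)$ is homotopic to a component of $\partial U$, and $\bigl|\,|\Sigma(U)|-|U|\,\bigr|\le\length(\partial U)$.
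\end{lem}

\begin{proof}
The first assertion follows from the description of $\Sigma(U)$. Let $\kappa(\sigma)$ be the total curvature, corners included, of a component $\sigma$ of $\partial U$. If $\sigma$ is essential, lift it to the corresponding hyperbolic cylinder. In Fermi coordinates $\kappa(\sigma)=\pm\int_\sigma\sinh r\,d\theta$, so $|\kappa(\sigma)|\le\length(\sigma)$. If $\sigma$ bounds a disc $D$, then $\kappa(\sigma)=\epsilon_\sigma(2\pi+|D|)$ and $|D|\le\length(\sigma)$. Here $\epsilon_\sigma=1$ if $U$ lies on the side of $D$, and $\epsilon_\sigma=-1$ otherwise. Since $\chi(U)-\sum\epsilon_\sigma=\chi(\Sigma(U))$, the Gauss--Bonnet formula gives the result.
\end{proof}

\begin{prop}\label{top}
Let $U_1,U_2,U_3$ be open sets with $U_1\cap U_3=\emptyset$, and let $\mathcal E$ be a finite dimensional space of real continuous functions on $S$. Suppose that for every nonzero $f\in\mathcal E$, one of the sets $U_k\cap\{f\ne0\}$ is not elementary. Then
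\[
2\pi\dim\mathcal E\le\bigl|\Sigma(U_1\cup U_2)\cup\Sigma(U_2\cup U_3)\bigr|.
\]
\end{prop}

\begin{proof}
Assume $\mathcal E\neq0$. By compactness there is a finite family of connected non-elementary open sets $W$ with two properties. Each $W$ is contained in some $U_k$; we fix such a $k$ and call it the \emph{type} of $W$. Each $f$ in the unit sphere $\mathbb S(\mathcal E)$ is nowhere zero on the closure of some $W$.

Let $G$ be the bipartite graph with two vertices $W^+,W^-$ for each $W$, in which $W^+$ is joined to $W'^-$ when $\Sigma(W)\cap\Sigma(W')\ne\emptyset$. Let $I(G)$ be the simplicial complex of sets of pairwise non-adjacent vertices. Exchanging signs is a free involution $\tau$ of $I(G)$, because $W^+$ and $W^-$ are adjacent. Given $f\in\mathbb S(\mathcal E)$, give $W^\pm$ the weight $\max\{0,\min_{\overline W}(\pm f)\}$. Since disjoint sets have disjoint cores, the normalized weights define an equivariant map $\mathbb S(\mathcal E)\to I(G)$.

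We use coefficients $\ZZ/2\ZZ$. Let $a$ be the class of the double cover $I(G)\to I(G)/\tau$. Its pull-back to the projective space of $\mathcal E$ shows that $a^{\dim\mathcal E-1}\ne0$. So the top degree $e_0$ in which $I(G)/\tau$ has cohomology is at least $\dim\mathcal E-1$. By the Gysin sequence the transfer is onto in degree $e_0$. It kills the constants, so the reduced homology $\tilde H_{e_0}(I(G))$ is nonzero.

Consider pairs $(G',e)$, where $G'$ is an induced subgraph and $\tilde H_e(I(G'))\ne0$. The empty graph is allowed, with $e=-1$. Such a $G'$ has no isolated vertex, since otherwise $I(G')$ is a cone. Let $v$ be a vertex of $G'$, and let $G''$ be obtained by removing $v$ and its neighbours. Then $I(G')$ is the union of $I(G'-v)$ and the cone over $I(G'')$, and these meet in $I(G'')$. By Mayer--Vietoris, $(G'-v,e)$ or $(G'',e-1)$ is again such a pair. We pass to one of them, and in the second case we say that $v$ is \emph{selected}.

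Start from $(G,e_0)$ and apply this operation to the positive vertices of types $1$ and $2$ until none is left. Let $A_1^+,\dots,A_p^+$ be the selected ones, in order, and put
\[
\Sigma_j=\Sigma\bigl(\Sigma(A_1)\cup\dots\cup\Sigma(A_j)\bigr).
\]
When $A_j^+$ is selected it has a neighbour $B^-$ in the current graph, and $B^-$ is adjacent to no earlier $A_i^+$. So the open set $\Sigma(B)$ meets $\Sigma_j$ and is disjoint from $\Sigma_{j-1}$. Hence the areas $|\Sigma_j|$ increase strictly, and $|\Sigma_p|\ge2\pi p$. Also $\Sigma_p\subset\Sigma(U_1\cup U_2)$.

Each remaining negative vertex is adjacent to no $A_j^+$. It has a neighbour, necessarily of type $3$, and so it is not of type $1$. Now apply the operation to the negative vertices until none is left, and let $B_1^-,\dots,B_{p'}^-$ be the selected ones. As before, $\Sigma'=\Sigma(\bigcup_j\Sigma(B_j))$ has area at least $2\pi p'$. It is disjoint from $\Sigma_p$ and contained in $\Sigma(U_2\cup U_3)$.

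The final graph has no edge and no isolated vertex, so it is empty. Therefore $e_0-p-p'=-1$, and $\dim\mathcal E\le p+p'$.
\end{proof}

\section{Functions supported in discs and annuli}\label{shardy}

For a Lipschitz function $f$ on $S$ put
\[
q(f)=\int_S|\nabla f|^2-\tfrac14f^2 .
\]
We call $f$ \emph{elementary} if $\{f\ne0\}$ is. Let $\rho(x)$ be the least $r$ such that the elements of $\Gamma$ which move a lift of $x$ by at most $2r$ generate a non-cyclic group. The functions $\inj\le\rho$ are $1$-Lipschitz. We write $N_r(A)$ for the open $r$-neighbourhood of $A$. We shall use the localization formula
\begin{equation}\label{ims}
\sum_k|\nabla(\chi_kf)|^2=|\nabla f|^2+f^2\sum_k|\nabla\chi_k|^2\qquad\text{when }\sum_k\chi_k^2=1 .
\end{equation}

\begin{lem}\label{elem}
Let $f$ be elementary, $B\subset S$ measurable and $h$ Lipschitz. Then
\begin{gather}
\int_B|\nabla f|^2\le2q(f)+\frac12\int_Bf^2,\label{e1}\\
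\int_S\langle\nabla h,\nabla (f^2)\rangle\le q(f)+\int_S(|h|+|\nabla h|)^2f^2,\label{e2}\\
\int_Se^{-2\rho}f^2\le3q(f).\label{e3}
\end{gather}
\end{lem}

\begin{proof}
Approximate $f$ by $\operatorname{sign}(f)(|f|-\epsilon)_+$ and treat the components separately. After filling in discs, we may assume that $f$ has compact support in an open disc or essential annulus $\Omega\subset S$. The gradient of a Busemann function, centred at a point at infinity fixed by $\pi_1(\Omega)$, defines a vector field $\xi$ on $\Omega$ with $|\xi|=1$ and $\dv\xi=1$. Put $\omega=\nabla f+\frac12f\xi$. Integration by parts gives $q(f)=\int|\omega|^2$, and \eqref{e1} follows. Next,
\[
2f\langle\omega,\nabla h+h\xi\rangle=\langle\nabla h,\nabla(f^2)\rangle+\dv(hf^2\xi).
\]
Integrating this identity gives \eqref{e2}.

Let $e^{2v}$ be the conformal factor of the complete hyperbolic metric of $\Omega$. The spectrum of a hyperbolic disc or annulus starts at $\frac14$, and the Dirichlet integral is conformally invariant. Hence $q(f)\ge\frac14\int(e^{2v}-1)f^2$. A component of the preimage of $\Omega$ in $\HH$ has cyclic stabilizer. So it omits a point at distance $r\le\rho(x)$ from any of its points lying above $x$. The Schwarz lemma for its inclusion in the punctured disc gives $e^{v(x)}\ge\sinh(b)/b$, where $b=\log\coth(r/2)\ge2e^{-\rho(x)}$. Thus $e^{2v}-1\ge b^2/3\ge\frac43e^{-2\rho}$, which proves \eqref{e3}.
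\end{proof}

We use Buser's Poincar\'e inequality \cite{Bu3}, \cite[\S5.6]{SC} in the following form. On any ball $B$ of radius $r\le5$ in $S$, embedded or not, $\int_Bf^2\le Cr^2\int_B|\nabla f|^2$ if $\int_B f=0$.

\begin{lem}\label{poinc}
There is a universal $C_0$ with the following property. For every finite set $Y\subset S$ there are a set $B\supset N_1(Y)$ and at most $C_0\#Y$ linear conditions on $f$ which imply $200\int_Bf^2\le\int_B|\nabla f|^2$.
\end{lem}

\begin{proof}
Let $B$ be the union of the $\epsilon$-balls centred on a maximal $\epsilon$-separated subset of $N_1(Y)$. Lifting to $\HH$ shows that there are at most $C\epsilon^{-2}\#Y$ balls, and that their overlap is bounded independently of $\epsilon\le1$. Require $f$ to have mean zero on each ball, and take for $\epsilon$ a small universal constant.
\end{proof}

The heat kernel of $\HH$ is at most $e^{-t/4}/(4\pi t)$ on the diagonal, and it has Gaussian decay. Since $e/48<1/16$, we can fix a universal $R_0\ge1$ such that the heat kernel of $S$ satisfies
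\begin{equation}\label{heat}
e^{4}\,p_{12}(x,x)\le\frac1{16\pi}\qquad\text{whenever }\inj(x)\ge R_0 .
\end{equation}

The next lemma removes from $S$ a set $F$ with small boundary, so that what remains has a spectral gap. This set $F$ is fixed for the rest of the paper.

\begin{lem}\label{folner}
There are universal constants $\mu\in(0,1)$ and $R_1$, and a finite union $F$ of unit balls, possibly empty, such that:
\begin{enumerate}
\item $N_2(F)\subset\{\inj\ge R_0\}$, $|N_2(F)|\le1.1\,|F|$ and $|\Sigma(N_1(F))|\ge0.9\,|F|$;
\item $N_2(F)\setminus F$ is covered by at most $|F|/(400C_0)$ unit balls;
\item with $V=\mathbf 1_F+\mathbf 1_{\{\rho\le R_1\}}$, we have $-\Delta+V\ge2\mu$ on $L^2(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ be a maximal $1$-separated subset of $S$, and join two of its points when their distance is at most $4$. This graph has bounded degree. For $A\subset P$ let $\partial A$ be the set of edges leaving $A$. Put $P_0=P\cap\{\inj\ge R_0+5\}$. For a small universal $\eta>0$, choose $F_0\subset P_0$ maximizing $\eta\#F_0-\#\partial F_0$, and let $F=N_1(F_0)$.

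Comparison with the empty set gives $\#\partial F_0\le\eta\#F_0\le2\eta|F|$. So $N_2(F)\setminus F$ is covered by at most $2\eta|F|$ unit balls, and its area is at most $7\eta|F|$. By the coarea formula, for some $t\in(0,1)$ the boundary of $N_t(F)$ is piecewise smooth and has length at most $8\eta|F|$. With Lemma \ref{area}, this gives (1) and (2) once $\eta$ is small.

If $A\subset P_0\setminus F_0$, comparison with $F_0\cup A$ gives $\#\partial A\ge\eta\#A$. By the discrete Cheeger inequality \cite{D}, every function $v$ supported in $P_0\setminus F_0$ then satisfies $\sum v^2\le C\sum_{p\sim p'}(v(p)-v(p'))^2$. For $v$ supported in $P_0$, the same holds after adding $C\sum_{F_0}v^2$ on the right. Now let $u$ be supported in $\{\inj\ge R_0+6\}$, and let $v(p)$ be its mean on $B(p,1)$. The Poincar\'e inequality on the balls $B(p,1)$ and $B(p,5)$, $p\in P_0$, gives
\begin{equation}\label{gap}
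\int u^2\le C\int\bigl(|\nabla u|^2+Vu^2\bigr).
\end{equation}

The same inequality is trivial for $u$ supported in $\{\rho\le R_1\}$. It also holds for $u$ supported in $\{\inj<\rho\}$, because this set is elementary and so $q(u)\ge0$. Indeed, above this set, the maximal cyclic subgroup containing the elements of least displacement is locally constant, and it is its own normalizer in $\Gamma$.

Let $b$ be large and put $R_1=R_0+7+2b$. Using the $1$-Lipschitz functions $\inj$ and $\rho$, we find $\chi_1,\chi_2,\chi_3$ with $\sum\chi_k^2=1$ and $|\nabla\chi_k|\le C/b$, supported respectively in
\[
\{\inj\ge R_0+6\},\qquad\{\rho\le R_1\},\qquad\{\inj\le R_0+6+b,\ \rho\ge R_0+7+b\}.
\]
Apply \eqref{gap} to each $\chi_ku$ and use \eqref{ims}. The error $Cb^{-2}\int u^2$ is absorbed when $b$ is a large universal constant. This proves (3).
\end{proof}

We can now prove the Hardy inequality.

\begin{lem}\label{hardy}
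There is a universal $C_1$ with the following property. Let $X\subset S$ be finite and nonempty, and let $K\ge C_1L$. Then there is a set $Y\subset S$ with $\#Y\le e^{-K}\#X$ such that every elementary $f$ which vanishes on $F$ satisfies
\[
\int_S\frac{f^2}{(K+d(\cdot,X))^2}\le C\Bigl(q(f)+\int_{N_1(Y)}f^2\Bigr).
\]
\end{lem}

\begin{proof}
By Lemma \ref{folner}(3) we can solve
\[
(-\Delta+V-\mu)u=\mathbf 1_{N_1(X)},
\]
and $\int u^2\le C\#X$. The solution lies in $W^{2,p}$ for all $p<\infty$. Testing against its negative part shows that $u\ge0$. Hence $(-\Delta+2)u\ge\mathbf 1_{N_1(X)}$. The kernel of $(-\Delta+2)^{-1}$ on $\HH$ is at least $ce^{-2r}$ at distance $r$, so $u\ge ce^{-2d(\cdot,X)}$.

Put $s=K-\log u$. Then
\[
s\le C(K+d(\cdot,X)),\qquad\Delta s\ge\mu-V+|\nabla s|^2 .
\]
Let $h=a/\max\{s,4\}$ with $a=\mu/4$. On $\{s>4\}$ we have
\begin{gather*}
-\Delta h=\frac{a\,\Delta s}{s^2}-\frac{2a|\nabla s|^2}{s^3}\ge\frac a{s^2}\Bigl(\mu-V+\frac{|\nabla s|^2}2\Bigr),\\
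(|h|+|\nabla h|)^2\le\frac{2a^2}{s^2}+\frac{2a^2|\nabla s|^2}{s^4}\le\frac a{s^2}\Bigl(\frac\mu2+\frac{|\nabla s|^2}2\Bigr).
\end{gather*}
On $\{s\le4\}$ the function $h$ is the constant $a/4$. The corner of $s\mapsto a/\max\{s,4\}$ is concave, so it adds a nonnegative measure to $-\Delta h$. Therefore \eqref{e2} gives
\[
\frac{a\mu}2\int_{\{s>4\}}\frac{f^2}{s^2}\le q(f)+\int_SVf^2+\int_{\{s\le4\}}f^2 .
\]
Since $f$ vanishes on $F$, \eqref{e3} gives $\int Vf^2\le3e^{2R_1}q(f)$. This proves the inequality, with $Y$ a maximal $1$-separated subset of $\{s\le4\}=\{u\ge e^{K-4}\}$.

It remains to count $Y$. We have $|\Delta u|\le2u+1$, and the projection to $S$ of a ball of radius $\frac12$ in $\HH$ has multiplicity at most $C\ell^{-2}$. So the interior elliptic estimate gives
\[
u(y)^2\le C+C\ell^{-2}\int_{B(y,1/2)}u^2 .
\]
The balls $B(y,\frac12)$, $y\in Y$, are disjoint. If $C_1$ is large, it follows that $\#Y\le Ce^{2L-2K}\#X\le e^{-K}\#X$.
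\end{proof}

\section{The nodal domains of a finite sum of eigenfunctions}\label{snodal}

Put $S_F=\{x:d(x,F)>1\}$, so that $S_F=S$ if $F$ is empty.

\begin{prop}\label{nodal}
Let $\alpha_1,\dots,\alpha_4$ be Lipschitz functions with $\sum\alpha_k^2=1$ and $\sum|\nabla\alpha_k|^2\le w$. Let $\delta>0$ satisfy $\delta+w\le\frac1{100}$, and let $Y\subset S$ be finite. Suppose that
\begin{equation}\label{star}
\int_S(\delta+w)f^2\le\frac18\Bigl(q(f)+\int_{N_1(Y)}f^2\Bigr)
\end{equation}
for every elementary $f$ which vanishes on $F$. Then there is a space $\mathcal E$ of smooth functions with
\[
\dim\mathcal E\ge n\bigl(\tfrac14+\delta\bigr)-\frac{|F|}{40}-C_0\#Y
\]
such that, for every nonzero $f\in\mathcal E$, one of the sets $S_F\cap\{\alpha_kf\ne0\}$ is not elementary.
\end{prop}

\begin{proof}
Let $\theta=\frac\pi2\min\{1,(d(\cdot,F)-1)_+\}$. For $f$ in the span of the eigenfunctions with eigenvalue $\le\frac14+\delta$, put
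\[
f_0=f\cos\theta,\qquad f_k=\alpha_kf\sin\theta\quad(1\le k\le4).
\]
We define $\mathcal E$ by two families of linear conditions.

First, we require $f_0$ to be orthogonal to the Dirichlet eigenfunctions of $N_2(F)$ with eigenvalue $\le\frac13$. By \eqref{heat} and the domain monotonicity of the heat kernel, their number is at most $|N_2(F)|/16\pi\le0.022\,|F|$. We then have
\begin{equation}\label{fzero}
q(f_0)\ge\frac14\int|\nabla f_0|^2\ge\frac1{12}\int f_0^2 .
\end{equation}
Second, we apply Lemma \ref{poinc} to the union of $Y$ and the centres of the balls in Lemma \ref{folner}(2). This costs at most $C_0\#Y+|F|/400$ conditions. It gives a set $B$ containing $N_1(Y)$ and $N_2(F)\setminus F$, with $200\int_Bf^2\le\int_B|\nabla f|^2$. So $\dim\mathcal E$ is as stated.

Let $f\in\mathcal E$ and suppose that $f_1,\dots,f_4$ are elementary. Put $Q=\sum_{k=0}^4q(f_k)\ge0$. By \eqref{ims}, \eqref{e1} and \eqref{fzero},
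\[
200\int_Bf^2\le\sum_k\int_B|\nabla f_k|^2\le4Q+\frac12\int_Bf^2,
\]
so $\int_Bf^2\le Q/49$. By \eqref{star} for $f_1,\dots,f_4$ and by \eqref{fzero} for $f_0$,
\begin{equation}\label{last}
\int_S(\delta+w)f^2\le\frac18\Bigl(Q+\int_Bf^2\Bigr).
\end{equation}
Finally $q(f)\le\delta\int f^2$ and $|\nabla\theta|^2\le3\cdot\mathbf 1_B$, so \eqref{ims} gives
\[
Q\le\int_S(\delta+w)f^2+3\int_Bf^2\le\frac Q8+\frac{4Q}{49}.
\]
Hence $Q=0$, and \eqref{last} shows that $f=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Write $A(R)=|\{\inj\ge R\}|$. We first find many points of large injectivity radius which are surrounded by short loops.

\begin{lem}\label{centres}
Let $R$ be larger than a universal constant. There are $m\ge0$ points $x_1,\dots,x_m$, at mutual distances $\ge10R$, such that $\inj(x_j)\ge R$ and
\begin{equation}\label{many}
A(R)\le Ce^{10R}(m+|F|).
\end{equation}
Moreover, for each $j$ there is a union $T_j$ of three geodesic loops at $x_j$, each of length $\le3R$, such that the core of any open set containing $T_j$ contains $B(x_j,\frac14)$.
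\end{lem}

\begin{proof}
Fix a universal $t\ge10$ with $t^2\ge3/\mu$, and assume $R>\max\{6t,R_1\}$. Lemma \ref{folner}(3), applied to the function $\min\{1,(\inj-R)_+/t\}$, gives $2\mu A(R+t)\le t^{-2}A(R)+|F|$. Thus
\[
A(R+t)\le\tfrac16A(R)+C|F| .
\]
Call a unit vector $v$ \emph{good} if $\inj(\exp(2tv))<R+t$. Call $x$ \emph{surrounded} if $\inj(x)\ge R$ and there are three good vectors at $x$ making angles $2\pi/3$. If $\inj(x)\ge R$ and $x$ is not surrounded, then at least a third of the directions at $x$ are not good. The geodesic flow preserves the Liouville measure, so these points have area at most $3A(R+t)$. The surrounded points therefore have area at least $\frac12A(R)-C|F|$. A maximal $10R$-separated family $x_1,\dots,x_m$ of them satisfies \eqref{many}.

Work in the disc model, with $0$ above $x_j$. Let $v$ be good and put $y=\tanh(t)\,v$. Some $\gamma\ne1$ in $\Gamma$ has $d(y,\gamma y)<2(R+t)$, and then $2R\le d(0,\gamma0)\le2R+6t\le3R$. If $a,b$ are the fixed points of $\gamma$, then $\sinh(\frac12d(z,\gamma z))$ is proportional, as a function of $z$, to $|z-a||z-b|/(1-|z|^2)$. Comparing $z=y$ with $z=0$, we get
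\[
|y-a||y-b|\le(1-|y|^2)\frac{\sinh(R+t)}{\sinh R}\le8e^{-t}.
\]
So $\gamma$ has a fixed point within angle $\frac1{10}$ of $v$.

The three good vectors give three such elements, and we let $T_j$ be the union of the corresponding loops. The three fixed points span an ideal triangle. Its sides subtend angles at most $\frac{2\pi}3+\frac15$ at $0$, so it contains $B(0,\frac14)$. The last assertion follows from the definition of the core.
\end{proof}

We shall choose a large universal constant $M$, and then a universal constant $C_2\ge C_1$ which is large in terms of $M$. Put
\[
K=C_2L,\qquad t_k=M^kK,\qquad R=t_4,\qquad\delta=e^{-9R}.
\]
Apply Lemma \ref{centres} with this $R$. Let $r$ be the distance to $T=\bigcup T_j$, and let $r'\ge r$ be the distance to $\{x_1,\dots,x_m\}$. Both are $+\infty$ if $m=0$.

\medskip
\noindent{\bf The partition of unity.} Let $\theta_k(t)$ be $0$ for $t\le t_k$, be $\frac\pi2$ for $t\ge t_{k+1}$, and be affine in $\log t$ in between. With $\beta=\sin\theta_3(r')$, put
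\begin{align*}
\alpha_1&=\beta\sin\theta_1(r),&\alpha_2&=\beta\sin\theta_0(r)\cos\theta_1(r),\\
\alpha_3&=\beta\cos\theta_0(r),&\alpha_4&=\cos\theta_3(r').
\end{align*}
Then $\sum\alpha_k^2=1$ and
\[
\sum|\nabla\alpha_k|^2\le w:=\frac{20}{(\log M)^2(K+r)^2}.
\]
The set $\{\alpha_4\ne0\}=\{r'<R\}$ is a disjoint union of embedded balls, so it is elementary. The sets $U_k=S_F\cap\{\alpha_k\ne0\}$, $k=1,2,3$, satisfy
\begin{equation}\label{supp}
U_1\cap U_3=\emptyset,\qquad U_1\cup U_2\subset\{r>t_0\},\qquad U_2\cup U_3\subset\{r<t_2,\ r'>t_3\}.
\end{equation}

\medskip
\noindent{\bf Verification of \eqref{star}.} Let $f$ be elementary and vanish on $F$. Choose a $1$-dense subset $X$ of $T$ with at most $10R$ points on each $T_j$. Lemma \ref{hardy} gives a set $Y_1$ with $\#Y_1\le10Re^{-K}m$ such that, if $M$ is large,
\[
\int_Swf^2\le\frac1{16}\Bigl(q(f)+\int_{N_1(Y_1)}f^2\Bigr).
\]
If $m=0$, then $w=0$ and we take $Y_1=\emptyset$.

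Next let $X'$ be a maximal $1$-separated subset of $\{\inj\ge R+1\}$, so that $\#X'\le CA(R)$. We claim that every $x$ with $\rho(x)\ge4R$ satisfies $d(x,X')\le2R+1$. The elements which move a lift $\tilde x$ by less than $8R$ generate a cyclic group. Choose $y$ at distance $2R$ from $\tilde x$ and, if this group is nontrivial, at distance $\ge2R$ from its axis. A nontrivial element $\gamma$ of the group has
\[
\sinh\bigl(\tfrac12d(y,\gamma y)\bigr)\ge\sinh(\ell/2)\cosh(2R)\ge\tfrac14e^{2R-L}\ge\sinh(R+1).
\]
The elements outside the group move $y$ by at least $4R$. So $y$ projects into $\{\inj\ge R+1\}$, which proves the claim.

Use \eqref{e3} on $\{\rho<4R\}$. On the complement, if it is nonempty, use Lemma \ref{hardy} for $X'$, with $20R$ in place of $K$. We obtain a set $Y_2$ such that
\[
\delta\int_Sf^2\le e^{-9R}(3e^{8R}+CR^2)\Bigl(q(f)+\int_{N_1(Y_2)}f^2\Bigr),
\]
and the factor in front is at most $\frac1{16}$. By \eqref{many}, $\#Y_2\le Ce^{-10R}(m+|F|)$. Thus \eqref{star} holds with $Y=Y_1\cup Y_2$. If $C_2$ is large, we also have $\delta+w\le\frac1{100}$ and
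\begin{equation}\label{cost}
C_0\#Y\le\frac{m+|F|}{200}.
\end{equation}

\medskip
\noindent{\bf The area saved.} We show that
\[
\Sigma=\Sigma(U_1\cup U_2)\cup\Sigma(U_2\cup U_3)
\]
misses $\Sigma(N_1(F))$ and all the balls $B(x_k,\frac14)$. The first assertion holds because $S_F$ and $N_1(F)$ are disjoint. By \eqref{supp}, $U_1\cup U_2$ is disjoint from the neighbourhood $\{r<t_0\}$ of $T$. So $\Sigma(U_1\cup U_2)$ misses the balls, by Lemma \ref{centres}.

It remains to treat $\Sigma(U_2\cup U_3)$. Take a generic $t\in(t_2+1,t_2+2)$. Let $W_j$ be the union of the $t$-balls centred at the points of $X\cap T_j$ where $r'\ge t_3-t_2-1$. The $W_j$ are disjoint and have piecewise smooth boundaries, and they cover $U_2\cup U_3$. If $M$ is large, $r'\ge t_3/2$ on $\overline{W_j}$, and both the area and the perimeter of $W_j$ are at most $CRe^{t_2}\le e^{t_3/8}$.

Suppose that $\Sigma(W_j)$ meets $B(x_k,\frac14)$. By Lemma \ref{area} its area is at most $2e^{t_3/8}$, so it cannot contain the embedded ball $B(x_k,t_3/4)$. This ball therefore contains a point $y$ of a boundary geodesic $\sigma$ of $\Sigma(W_j)$. The length of $\sigma$ is at least $2\inj(y)\ge1$, and $\sigma$ is homotopic to a component $\sigma'$ of $\partial W_j$.

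Lift both curves to the cylinder associated with $\sigma$. The orthogonal projection maps $\sigma'$ onto $\sigma$, and it contracts lengths at distance $z$ from $\sigma$ by a factor at least $\cosh z$. The curve $\sigma'$ stays at distance $\ge t_3/4$ from $y$. So its part above the unit segment of $\sigma$ centred at $y$ is at distance $\ge t_3/4-1$ from $\sigma$. Hence
\[
\length(\sigma')\ge\cosh(t_3/4-1)>e^{t_3/8},
\]
a contradiction. Since $\Sigma(U_2\cup U_3)\subset\bigcup_j\Sigma(W_j)$, the assertion is proved.

\medskip
\noindent{\bf End of the proof.} A ball of radius $\frac14$ in $\HH$ has area greater than $0.19$. So
\[
|S|-|\Sigma|\ge\max\{0.9\,|F|,\,0.19\,m\}\ge0.45\,|F|+0.095\,m .
\]
The space $\mathcal E$ given by Proposition \ref{nodal} satisfies the hypothesis of Proposition \ref{top}, because $\{\alpha_4\neq0\}$ is elementary. Using \eqref{cost} and $|S|=2\pi(2g-2)$, we get
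\begin{align*}
n\bigl(\tfrac14+\delta\bigr)&\le2g-2-\frac{0.45\,|F|+0.095\,m}{2\pi}+\frac{|F|}{40}+\frac{m+|F|}{200}\\
&\le2g-2-\frac{m+|F|}{100}.
\end{align*}
By \eqref{many}, $(m+|F|)/100\ge e^{-11R}A(R)$. Since $R=M^4C_2L$, the theorem holds with $C=11M^4C_2$. \qed

\section{Proof of Theorem \ref{second}}

Let $K\ge L$ and let $X$ be a maximal $1$-separated subset of $S$. The balls of radius $\ell/2$ around its points are embedded and disjoint, so $\#X\le Ce^{2K}(2g-2)$. Apply Lemma \ref{hardy} to $X$, with a large universal multiple of $K$ in place of $K$. We get a set $Y$ with $C_0\#Y\le e^{-K}(2g-2)$. Since $d(\cdot,X)\le1$, inequality \eqref{star} holds with $w=0$ and $\delta=c/K^2$.

Apply Proposition \ref{nodal} with $\alpha_1=1$ and $\alpha_2=\alpha_3=\alpha_4=0$. Then apply Proposition \ref{top} with $U_1=S_F$ and $U_2=U_3=\emptyset$. As $\Sigma(S_F)$ misses $\Sigma(N_1(F))$, we obtain
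\[
n\bigl(\tfrac14+\delta\bigr)\le2g-2-\frac{0.9\,|F|}{2\pi}+\frac{|F|}{40}+e^{-K}(2g-2)\le(2g-2)(1+e^{-K}).
\]
For $K=\log(2g/\ell)$ the right side is less than $2g-1$, which gives the last assertion. \qed

\section{Conclusion}

Buser's construction shows what can be expected from bounds of this kind.

\begin{remark}\label{sharp}
For every $g\ge2$ and $\ell\le1/e$ there is a hyperbolic surface of genus $g$ and systole $\ell$ with $\lambda_{2g-2}\le\frac14+C/L^2$.
\end{remark}

Take a pants decomposition whose $3g-3\ge2g-1$ curves all have length $\ell$. By the collar theorem \cite[Chapter 4]{Bu2}, these curves realize the systole and have disjoint collars of half-width at least $L$. In each collar, let $r$ be the signed distance to the geodesic. Consider the function equal to $\sin(2\pi r/L)/\sqrt{\cosh r}$ for $L/2\le r\le L$ and to $0$ elsewhere. Its Rayleigh quotient is at most $\frac14+4\pi^2/L^2+e^{-L}$, and the min-max principle gives the remark.

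Together with Theorem \ref{second}, this shows that for $\ell\le\min\{1/g,1/e\}$ the least possible gap in genus $g$ and systole $\ell$ lies between $c/L^2$ and $C/L^2$.

The lower bounds for $\lambda_{2g-2}$ in Theorems \ref{main} and \ref{second} also hold for every smooth metric of curvature $\le-1$. By the Ahlfors--Schwarz lemma, such a metric is at most the hyperbolic metric in its conformal class. So its eigenvalues are no smaller and its systole is no larger.

We have not computed the exponent in Theorem \ref{main}, and we do not expect a power of $\ell$ to be the right order.

\medskip
\noindent{\bf Conjecture.} There is a universal $c>0$ such that $\lambda_{2g-2}\ge\frac14+c/L^2$ for all closed hyperbolic surfaces.

\medskip
Theorem \ref{main} proves this, with a constant depending only on $\epsilon$, when $\ell\ge\epsilon$. Theorem \ref{second} does so when $\ell\le g^{-\epsilon}$. The loss in between comes from the condition $K\ge C_1L$ in Lemma \ref{hardy}, which is needed because a long collar has small area. It forces $R$ to be a multiple of $L$, and \eqref{e3} then loses a factor exponential in $R$.

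Our results concern closed surfaces. They say nothing about the conjecture of Otal and Rosas \cite{OR} on the small cuspidal eigenvalues of surfaces of finite area.

\end{document}
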